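\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Spectrally solitary hyperbolic manifolds exist in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Gad}{\bar{G}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\proofend}{\hfill$\square$\medskip}

\begin{document}
\maketitle

\begin{abstract}
Call a closed hyperbolic manifold \emph{solitary} if no other hyperbolic
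manifold shares its Laplace spectrum.
We show that in every dimension $n\geq 3$ there is an infinite tower of
solitary manifolds in each commensurability class of closed arithmetic manifolds
(of simplest type, if $n\equiv 1 \bmod 4$).
In dimension $3$, every closed congruence manifold has a solitary finite cover.
In dimensions $3$, $4$ and $5$ these manifolds are determined by their spectra
among all closed Riemannian manifolds.
On the way we show that the Laplace spectrum of any closed hyperbolic manifold
determines the holonomy of almost every closed geodesic,
and hence whether the manifold is orientable.
\end{abstract}

\section{Statement}

Let $M$ be a closed hyperbolic $n$-manifold, connected but possibly
non-orientable.
By its \emph{Laplace spectrum} we mean the eigenvalues of the Laplacian on
functions, with multiplicities.
Call $M$ \emph{solitary} if every closed hyperbolic manifold with the same
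Laplace spectrum is isometric to $M$.
When $n\leq 5$ this implies that $M$ is determined by its spectrum among all
closed Riemannian manifolds (see section \ref{sec:imp}).

Many hyperbolic manifolds are not solitary.
The problem we take up is whether, in each dimension, any are.

\begin{theorem}\label{th:main}
Let $M_0$ be a closed arithmetic hyperbolic manifold of dimension $n\geq 3$.
If $n\equiv 1 \pmod 4$, assume that $M_0$ is of simplest type,
that is, defined by a quadratic form.
\begin{enumerate}
\item
The commensurability class of $M_0$ contains an infinite tower of finite
covers, all of whose members are solitary.
\item
If $n=3$ and $M_0$ is a congruence manifold, the members of the tower can be
taken to cover $M_0$.
\end{enumerate}
\end{theorem}

Closed manifolds of simplest type exist in all dimensions,
so solitary manifolds do too.

The spectral part of the proof has nothing to do with arithmeticity.
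Parallel transport around a closed geodesic gives a conjugacy class in
$O(n-1)$, its \emph{holonomy}.
We take geodesics to be oriented, and measure the density of a set of
primitive closed geodesics by ordering them by length.

\begin{theorem}\label{th:match}
Let $M_1,M_2$ be Laplace-isospectral closed hyperbolic manifolds of dimension
$n\geq 3$.
Apart from a set of density zero on each side, their primitive closed
geodesics can be matched by a bijection preserving length and holonomy.
Moreover, $M_1$ is orientable if and only if $M_2$ is.
\end{theorem}

\section{Examples}\label{sec:ex}

Here are some solitary manifolds. The proofs come in sections
\ref{sec:details} and \ref{sec:imp}.

Let $k=\Q(\theta)$ with $\theta^3=\theta+1$, and let $B$ be the quaternion
algebra over $k$ ramified at the real place and at the prime of norm $5$.
(This is the algebra of the Weeks manifold.)
Let $m>1$ be an integer prime to $10$.
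The elements of norm $1$ in a maximal order of $B$ that are congruent to $1$
modulo $m$ form the group of a solitary $3$-manifold.

For even $n\geq 4$, take the spin group of
\[
q=-\sqrt2\,x_0^2+x_1^2+\cdots+x_n^2
\]
over $\Q(\sqrt2)$.
Keep the elements that lie in a chosen maximal pro-$2$ subgroup at the prime
$\sqrt2$, lie in a chosen maximal pro-$3$ subgroup at the prime $3$,
and are integral at all other primes.
They form the group of a solitary $n$-manifold.

To recognize such a group we will need the eigenvalues of its elements,
and so the holonomy of geodesics as well as their length.
The trace formula does not hand this over.
In dimension $3$, a geodesic of length $\log\lambda$ is weighted by
$1/(\lambda^2-2\lambda\cos\phi+1)$ if its holonomy is a rotation through
$\phi$, and by $1/(\lambda^2-1)$ if its holonomy is a reflection.
So at length $\log 2$, a reflection sounds exactly like a rotation through
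$\pi/3$.
We will see that this kind of coincidence requires $\lambda$ to have small
degree, and that $\lambda$ rarely does.

\section{Background}

Vign\'eras \cite{vigneras} and Sunada \cite{sunada} showed how to produce
isospectral hyperbolic manifolds, and there are now arbitrarily large
isospectral families in each dimension (McReynolds \cite{mcreynolds}).

In the other direction, Wolpert \cite{wolpert} showed that a generic
hyperbolic surface is determined by its spectrum.
That argument needs moduli, which are missing when $n\geq 3$.
Hodgson and Masai \cite{hm} found infinitely many Dehn fillings of the
figure-eight knot complement that are determined among orientable hyperbolic
$3$-manifolds by their volume, and hence by their spectrum.
These have bounded volume.
For $n\geq 4$ we know of no earlier example of a solitary manifold.

The closest work is that of Katz and McReynolds \cite{km}.
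Responding to a question of Reid \cite{reid}, they show, under mild conditions
on the level, that an orientable manifold isospectral to a principal
congruence surface is a principal congruence surface for the same quaternion
algebra and level.
If the algebra has only one conjugacy class of maximal orders, the surface is
therefore determined.
In dimension $3$ they obtain the same conclusion under the extra hypothesis
that the complex lengths of the unknown manifold occur among those of the
given one.
We need no hypothesis on complex lengths, orientability, or class numbers.
The way our proof ends, by trapping the unknown group inside a congruence
group and comparing volumes, is theirs.

The way it begins comes from Doyle and Rossetti \cite{dr:verso,dr:orb}.
They break Selberg's counting trace into the contributions of conjugacy
classes, and recover the classes by proving the contributions independent.
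Where independence fails, as it does for geodesics of equal length, they
use the fact that the coefficients count geodesics.
In dimension $2$ this recovers everything, including orientability.
In dimension $3$ one cannot expect as much:
Bartel and Page \cite{bp} have found hyperbolic $3$-orbifolds that are
isospectral on functions but not on $1$-forms.
Theorem \ref{th:match} says that the method still recovers almost everything.

Applying Galois theory to the lengths of well-chosen geodesics is an idea of
Chinburg, Hamilton, Long and Reid \cite{chlr} and of Prasad and Rapinchuk
\cite{pr}, who used it to determine commensurability classes.
The sieve in Lemma \ref{lem:sieve} is of the kind used for random walks in
\cite{jkz,lr}.

\section{What we need from Selberg}

Identify $\Isom(H^n)$ with the group of matrices preserving the form
$q_0=-x_0^2+x_1^2+\cdots+x_n^2$ and the upper sheet of the hyperboloid
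$q_0=-1$. An isometry preserves orientation when its determinant is $1$.
For $M=\Gamma\backslash H^n$, following \cite{dr:orb}, the
\emph{counting trace} is
\[
C(s)=\int_M \#\{\gamma\in\Gamma: d(x,\gamma x)\leq s\}\,dx .
\]

\begin{prop}[Selberg \cite{selberg}]\label{prop:selberg}
Laplace-isospectral closed hyperbolic manifolds have the same counting trace.
Writing $\Gamma_\gamma$ for the centralizer of $\gamma$, we have
\[
C(s)=\sum_{[\gamma]}
\Vol\{x\in\Gamma_\gamma\backslash H^n: d(x,\gamma x)\leq s\},
\]
where the sum runs over the conjugacy classes of $\Gamma$.
\end{prop}

For the first statement, let $\varphi$ be smooth, even and compactly supported.
The operator with kernel $\sum_\gamma\varphi(d(x,\gamma y))$ acts on each
Laplace eigenspace by a scalar depending only on $\varphi$, $n$ and the
eigenvalue, and its trace is $\int\varphi\,dC$.

We will also use the Chebotarev form of the prime geodesic theorem.

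\begin{prop}[Parry--Pollicott \cite{pp}]\label{prop:cheb}
Let $\Phi$ be a finite quotient of $\Gamma$, and $X$ a conjugation-invariant
subset of $\Phi$.
The primitive closed geodesics whose conjugacy classes map into $X$ have
density $|X|/|\Phi|$.
\end{prop}

\section{What we need from arithmetic}

For a quadratic space $V$ over a finite field of odd order, let $\Omega(V)$ be
the subgroup of $O(V)$ on which the determinant and the spinor norm are
trivial.

\begin{prop}\label{prop:reduce}
Let $\Gamma$ be the group of a closed hyperbolic $n$-manifold, $n\geq 3$.
After conjugation, $\Gamma$ has entries in a number field $K\subset\R$.
For any such $K$, let $\mathfrak p_1,\ldots,\mathfrak p_r$ be primes of $K$
of degree one whose norms $p_i$ are distinct and sufficiently large, and let
$V_i=(\F_{p_i}^{n+1},q_0)$.
Then the image of $\Gamma$ in $\prod O(V_i)$ contains $\prod\Omega(V_i)$.
\end{prop}

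The first statement follows from local rigidity \cite[Chapter VI]{rag}.
Since $\Gamma$ is a lattice, its Zariski closure contains $SO(q_0)$, and the
second statement for one prime is the strong approximation theorem of
Weisfeiler and Nori \cite{weisfeiler,nori}.
For several primes it follows by Goursat's lemma, the $\Omega(V_i)$ being
perfect groups with no simple quotient in common.

An arithmetic commensurability class is described by a number field $k$ and a
simply connected, absolutely almost simple $k$-group $G$.
If $n\geq4$, then $k\subset\R$ is totally real and $G(\R)=\Spin(n,1)$.
If $n=3$, then $k\subset\C$ has just one complex place, $G$ is the norm-one
group of a quaternion algebra $B$, and $G(\C)=SL_2(\C)=\Spin(3,1)$.
In both cases $G$ is compact at the other infinite places.
Simplest type means that $G$ is the spin group of a quadratic form over $k$.
We consider only classes of closed manifolds.

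Let $\Gad$ be the adjoint group, and $\pi:\Spin(n,1)\to\Isom(H^n)$ the natural
map, whose kernel is $\pm1$.
For a rational prime $p$ put $G_p=G(k\otimes\Q_p)$, and likewise $\Gad_p$.
Let $\Af$ be the finite adeles of $k$.
For a compact open subgroup $U\subset G(\Af)$ put
\[
\Lambda_U=G(k)\cap U,\qquad M_U=\pi(\Lambda_U)\backslash H^n .
\]
The manifolds in the class are those commensurable with the $M_U$,
and the \emph{congruence manifolds} are those covered by some $M_U$.
Fix an integer $D$ and semisimple models of $G$ and $\Gad$ over
$\OO_k[1/D]$, and write $\OO_p=\OO_k\otimes\Z_p$.

\begin{prop}\label{prop:standard}
The following hold.
\begin{enumerate}
\item
An orientation-preserving lattice commensurable with $\pi(\Lambda_U)$ lies in
$\Gad(k)$ {\rm\cite{borel}}.
\item
$G(k)$ is dense in $G(\Af)$ {\rm\cite[Theorem 7.12]{platrap}}.
Hence the covolume of $\Lambda_U$ is inversely proportional to the Haar
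measure $\vol(U)$.
\item
For $W$ compact and open, $\Gad(k)\backslash\Gad(\Af)/W$ is finite
{\rm\cite[Theorem 5.1]{platrap}}.
\item
Every pro-$p$ subgroup of $G_p$ lies in a maximal one.
The maximal ones are open, and conjugate in $G_p$
{\rm\cite[Theorem 3.10]{platrap}}.
\item
For $p\nmid D$, the compact subgroups of $G_p$ of largest measure are the
$\Gad_p$-conjugates of $G(\OO_p)$, and $G(\OO_p)$ properly contains a maximal
pro-$p$ subgroup of $G_p$ {\rm\cite[2.5, 3.7, 3.8]{tits:local}}.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:comm}
Let $M_1,M_2$ be closed orientable hyperbolic $n$-manifolds with the same set
of lengths of closed geodesics, and let $M_1$ be arithmetic, given by $(k,G)$.
\begin{enumerate}
\item
{\rm(Prasad--Rapinchuk \cite{pr}; Garibaldi \cite{garibaldi} for $n=7$.)}
If $n\geq4$, then $M_2$ is arithmetic, given by a pair $(k,G')$, where $G$ and
$G'$ have the same Tits index over every completion of $k$.
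If also $n\not\equiv1\pmod 4$, then $G'\cong G$.
\item
{\rm(Chinburg--Hamilton--Long--Reid \cite{chlr}.)}
If $n=3$ and $M_2$ is also arithmetic, then $M_1$ and $M_2$ are commensurable.
\end{enumerate}
\end{prop}

The results of \cite{pr} that we use are unconditional, because our groups
have real rank one.

\section{Outline}

From the counting trace we read off the volume and, for each length, a
weighted count of the geodesics of that length.
The weights depend on holonomy, and being numbers, they are certainly not
independent over $\R$.
But they enter with rational coefficients.
When the characteristic polynomial of a geodesic is as irreducible as it can
be, its weight is independent over $\Q$ of all competing weights.
Such geodesics can therefore be counted.
A sieve shows that almost all geodesics are of this kind, which proves
Theorem \ref{th:match}.

These geodesics turn up in every coset of every subgroup of finite index.
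So a congruence satisfied by all the eigenvalues of one group passes to the
other group.
We choose a group that is as large as possible subject to such congruences.
An isospectral group satisfies them too and has the same covolume,
so it is also as large as possible, and the two are conjugate at every prime.

At this point we might be looking at one of Vign\'eras's pairs, which are
conjugate locally but not globally.
We prevent this by imposing the congruences at enough primes to kill the
relevant class number.

\section{Details}\label{sec:details}

Let $\gamma\neq1$ be an element of $\Gamma$, with length $\ell$ and holonomy
$A\in O(n-1)$, and put $\lambda=e^\ell$.
Its characteristic polynomial
\[
P_\gamma(x)=(x-\lambda)(x-\lambda^{-1})\det(x-A)
\]
determines its conjugacy class in $\Isom(H^n)$.
The centralizer $\Gamma_\gamma$ is generated by a primitive element of which
$\gamma$ is the $j$-th power, for some $j=j(\gamma)\geq1$.

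\begin{lemma}\label{lem:weight}
The Laplace spectrum determines the volume, the set of lengths of closed
geodesics, and for each $\ell=\log\lambda$ the number
\[
\Theta(\ell)=\sum_{[\gamma]:\ \ell(\gamma)=\ell}
\frac{1}{j(\gamma)\det(\lambda-A_\gamma)} .
\]
\end{lemma}

{\bf Proof.}
In the upper half-space we may take $\gamma(x,y)=(\lambda Ax,\lambda y)$, with
$1\leq y<e^{\ell/j}$ as fundamental domain for $\Gamma_\gamma$.
Put $u=x/y$. The volume element is $du\,dy/y$, and $\gamma$ moves $(x,y)$
through a distance $d$ given by
\[
\cosh d=\cosh\ell+\frac{|(\lambda A-1)u|^2}{2\lambda}.
\]
So $[\gamma]$ contributes nothing to $C(s)$ for $s\leq\ell$, and for $s>\ell$
it contributes
\[
\frac{\omega\,\ell}{j\det(\lambda-A)}
\bigl(2\lambda(\cosh s-\cosh\ell)\bigr)^{(n-1)/2},
\]
where $\omega$ is the volume of the unit ball in $\R^{n-1}$.
The identity contributes the constant $C(0)=\Vol(M)$.
The lengths form a discrete set and $\det(\lambda-A)>0$, so we can read off the
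shortest length $\ell$ and $\Theta(\ell)$, subtract, and continue.
\proofend

Now let $M_i=\Gamma_i\backslash H^n$, $i=1,2$, be Laplace-isospectral.
Fix a number field $K\subset\R$ containing the entries of a conjugate of each
$\Gamma_i$.
The polynomial $P_\gamma\in K[x]$ is always divisible by
\[
F_\gamma=
\begin{cases}
x-\det\gamma & \text{if $n$ is even},\\
1 & \text{if $n$ is odd and $\det\gamma=1$},\\
x^2-1 & \text{if $n$ is odd and $\det\gamma=-1$}.
\end{cases}
\]
Put $Q_\gamma=P_\gamma/F_\gamma$.
Call $\gamma$, its geodesic, and $P_\gamma$ \emph{generic} if $Q_\gamma$ is
irreducible over $K$.

\begin{lemma}\label{lem:indep}
Each generic polynomial belongs to the same number of primitive closed
geodesics in $M_1$ as in $M_2$.
Every generic element of $\Gamma_2$ is conjugate in $\Isom(H^n)$ to an element
of $\Gamma_1$, and vice versa.
\end{lemma}

{\bf Proof.}
Let $\gamma$ be a generic element of either group, of length
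$\ell=\log\lambda$.
Then $Q=Q_\gamma$ is the minimal polynomial of $\lambda$ over $K$.
It has degree at least $2$, and $\lambda^{-1}$ is among its roots.
If $\delta$ is any element of either group with length $\ell$, then
$P_\delta=Qf$, where $f\in K[x]$ is monic of degree $\deg F_\gamma$ and has its
roots on the unit circle. Also
\[
\det(\lambda-A_\delta)=\frac{Q'(\lambda)}{\lambda-\lambda^{-1}}\,f(\lambda).
\]
Sum $1/j(\delta)$ over the classes with $P_\delta=Qf$, first in $\Gamma_1$ and
then in $\Gamma_2$, and let $a_f\in\Q$ be the difference.
By Lemma \ref{lem:weight},
\[
\sum_f \frac{a_f}{f(\lambda)}=0 .
\]
We claim that $a_f=0$ for $f=F_\gamma$.

If $F_\gamma=1$ there is only one term.
If $F_\gamma$ has degree $1$, the possibilities are $f=x\pm1$.
A non-trivial relation would make $(\lambda+1)/(\lambda-1)$ rational, whereas
$\lambda\notin K$.
If $F_\gamma=x^2-1$, the other possibilities are $f=x^2-bx+1$ with $b\in K$.
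Multiplying the relation by $\lambda$ gives
\[
\frac{a_{x^2-1}}{\lambda-\lambda^{-1}}
+\sum_b\frac{a_{x^2-bx+1}}{\lambda+\lambda^{-1}-b}=0 .
\]
The $K$-automorphism $\lambda\mapsto\lambda^{-1}$ of $K(\lambda)$ changes the
sign of the first term and fixes the rest. So the first term vanishes.

This proves the claim, and with it the second statement.
For the first, note that if $\delta^j$ is generic then so is $\delta$:
the degree of $e^{\ell(\delta)}$ over $K$ is at least that of its $j$-th power,
which is $\deg Q_{\delta^j}\geq\deg Q_\delta$.
By induction on length, then, the imprimitive classes with a given generic
polynomial contribute equally on the two sides.
Hence so do the primitive ones.
\proofend

\begin{lemma}\label{lem:sieve}
Let $\Gamma$ be $\Gamma_1$ or $\Gamma_2$.
\begin{enumerate}
\item
The generic primitive closed geodesics have density one.
\item
Every coset of every subgroup of finite index contains a generic element.
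\item
Some coset of some subgroup of finite index consists of generic elements.
\end{enumerate}
\end{lemma}

{\bf Proof.}
Put $N=n+1$.
Take a large prime $p\equiv1\pmod4$ that splits completely in $K$, and reduce
$\Gamma$ modulo a prime above it.
The quadratic space $V=(\F_p^N,q_0)$ is split.
Define $F_g$ and $Q_g$ for $g\in O(V)$ as before, and consider three kinds of
element.
\begin{itemize}
\item[(a)]
$F_g\neq1$ and $Q_g$ is irreducible.
\item[(b)]
$F_g=1$ and $Q_g$ is a product of two distinct irreducible polynomials, each
with its set of roots closed under inversion.
\item[(c)]
$F_g=1$ and $Q_g$ is a product of two distinct irreducible polynomials, whose
sets of roots are exchanged by inversion.
\end{itemize}
If $\gamma$ reduces to kind (a) at some prime, it is generic.
The same is true if it reduces to kind (b) at one prime and to kind (c) at
another. For the roots of a proper factor of $Q_\gamma$ would be closed under
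inversion by (b), and disjoint from their inverses by (c).

The polynomial $F_g$ is constant on each coset of $\Omega(V)$.
We claim that each kind permitted by $F_g$ makes up at least a fraction
$c=1/(12N^2)$ of the coset.

Let $E_d$ be $\F_{p^{2d}}$ with the quadratic form
$\mathrm{Tr}_{\F_{p^d}/\F_p}(x^{1+p^d})$.
This is the non-split space of dimension $2d$, and the elements with
$t^{1+p^d}=1$ act on it by multiplication.
For kind (a), embed $E_d$ in $V$, where $2d=N-\deg F_g<N$, and let $T$ be this
group of multiplications.
Let $z\in O(V)$ be trivial on $E_d$, with characteristic polynomial $F_g$ on
$E_d^\perp$.
For kind (b), write $V=E_1\perp E_{N/2-1}$, and let $T$ be the product of the
two groups of multiplications.
For kind (c), write $V$ as the sum of $\F_{p^{N/2}}$ and its dual, and let
$T=\F_{p^{N/2}}^\times$.
In the last two cases put $z=1$.

In each case $T$ is the group of points of a maximal torus in a special
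orthogonal group.
The preimage of that torus in the spin group is connected, so by Lang's theorem
the spinor norm is non-trivial on $T$.
Thus half of $Tz$ lies in our coset.
An element of $Tz$ is of the required kind unless a coordinate lies in a proper
subfield or two eigenvalues coincide, and the fraction of such exceptions tends
to $0$ as $p$ grows.
So at least $|T|/3$ elements of $Tz$ are in the coset and of the required kind.
Each has distinct eigenvalues, so its centralizer in $O(V)$ is
$T\times\{\pm1\}^{\deg F_g}$.
Each is conjugate to at most $N^2$ elements of $Tz$, since the one or two
coordinates of such an element are among its eigenvalues.
Their conjugates all lie in the coset, and number at least
\[
\frac{|T|}{3N^2}\cdot\frac{|O(V)|}{4|T|}=c\,|O(V)| .
\]
This proves the claim.

Now reduce modulo $r$ pairs of primes at once.
By Proposition \ref{prop:reduce} the image of $\Gamma$ is a union of cosets of
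$\prod\Omega(V_i)$.
Outside a conjugation-invariant subset making up a fraction at most
$(1-c^2)^r$ of the image, some pair of primes certifies that every preimage is
generic.
Taking $r=1$ gives part 3.
Letting $r\to\infty$ and using Proposition \ref{prop:cheb} gives part 1.

For part 2 we may assume that the subgroup is normal.
By Proposition \ref{prop:cheb}, the primitive classes meeting a given coset have
positive density, so one of them is generic.
\proofend

{\bf Proof of Theorem \ref{th:match}.}
Lemma \ref{lem:indep} matches the generic primitive geodesics, and these have
density one.
If one manifold is non-orientable, its orientation-reversing elements form a
coset of a subgroup of index $2$.
One of them is generic, and so has a conjugate in the other group.
\proofend

We turn to Theorem \ref{th:main}.
From now on $(k,G)$ describes a commensurability class allowed there.

\begin{lemma}\label{lem:comm}
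Suppose $\Lambda_U$ is torsion-free.
Any closed hyperbolic manifold $M'$ Laplace-isospectral to $M_U$ is orientable
and commensurable with $M_U$.
\end{lemma}

{\bf Proof.}
Orientability comes from Theorem \ref{th:match}, and the sets of lengths agree
by Lemma \ref{lem:weight}.
Proposition \ref{prop:comm} leaves two cases to treat.

Suppose $n\equiv1\pmod4$, so that $G=\Spin(q)$ has type $D_r$ with $r$ odd.
We must show that $G'\cong G$.
The two groups are of inner type at the same places, so by Chebotarev's theorem
$G'$ is the inner twist of $G$ by some $\xi\in H^1(k,\Gad)$.
They are isomorphic over each completion $k_v$.
Indeed, over $\R$ the Tits index determines the group.
Over a $p$-adic field the inner forms of a given group of this type are told
apart by their ranks, which are $r$, $r-2$, $(r-3)/2$ in the inner case and
$r-1$, $(r-1)/2$ in the outer case \cite{tits:class}.
So $\xi$ becomes trivial in $H^1(k_v,\mathrm{Aut}\,G)$.
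A reflection of $q$ is a rational point of the non-identity component of
$\mathrm{Aut}\,G$, so the map $H^1(k_v,\Gad)\to H^1(k_v,\mathrm{Aut}\,G)$ has
trivial kernel.
Thus $\xi$ is everywhere locally trivial.
By the Hasse principle for adjoint groups \cite[Theorem 6.22]{platrap}, it is
trivial.

Suppose $n=3$. We must show that the group $\Gamma'\subset PSL_2(\C)$ of $M'$
is arithmetic.
Let $\tau(\gamma)=\tr\Ad\gamma=(\tr\gamma)^2-1$.
For any subgroup $\Gamma''$ of finite index, $\tau(\Gamma'')$ generates the
invariant trace field $k'$ \cite[\S3.3]{macreid}, and $\Ad\Gamma''$ spans the
$3\times3$ matrices.
By Lemmas \ref{lem:indep} and \ref{lem:sieve}, there is a coset
$\gamma_0\Gamma''$ on which each value of $\tau$, or its complex conjugate,
lies in $\tau(\Lambda_U)\subset k$.

We claim that $k'$ lies in $k$ or in its complex conjugate $\bar k$.
If not, take automorphisms $\sigma_1,\sigma_2$ of $\C$ that are the identity on
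$k$ and $\bar k$ respectively, neither being the identity on $k'$.
Then $(\tau-\sigma_1\tau)(\tau-\sigma_2\tau)$ vanishes on $\gamma_0\Gamma''$.
Shrink $\Gamma''$ so that its image under
$\Ad\oplus\,\sigma_1\Ad\oplus\,\sigma_2\Ad$ has connected Zariski closure.
Then one factor $\tau-\sigma_i\tau$ vanishes on the whole coset.
The irreducible representations $\Ad$ and $\sigma_i\Ad$ of $\Gamma''$ now share
a non-zero matrix coefficient, so they are equivalent, and $\sigma_i$ is the
identity on $k'$. This contradiction proves the claim.

After a reflection, $k'\subset k$.
The field $k'$ is not real and the proper subfields of $k$ are totally real,
so $k'=k$.
On $\gamma_0\Gamma''$ the values of $\tau$ are algebraic integers.
Their images under the real embeddings of $k$ lie in $[-1,3]$, since this holds
for $\tau(\Lambda_U)$, and complex conjugate numbers have the same real
Galois conjugates.
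Choose $\delta_i\in\Gamma''$ so that the $\Ad(\gamma_0\delta_i)$ form a basis
of the matrices, and write $1=\sum c_i\Ad(\gamma_0\delta_i)$.
Pairing with the basis by the trace shows that $c_i\in k$. For
$\gamma\in\Gamma''$ we get
\[
\tau(\gamma)=\sum_i c_i\,\tau(\gamma_0\delta_i\gamma),
\]
so $\tau$ is bounded on $\Gamma''$ at each real or finite place of $k$.
Applying this to the powers of $\gamma$, we see that the eigenvalues of
$\Ad\gamma$ have absolute value $1$ above all those places.
So the traces in $\Gamma''$ are algebraic integers.
Its quaternion algebra ramifies at each real place, because a Zariski-dense
subgroup of $PGL_2(\R)$ contains hyperbolic elements.
As $k$ has one complex place, $\Gamma''$ is arithmetic
\cite[Theorem 8.3.2]{macreid}.
\proofend

Call $g\in G(\C)$ \emph{$p$-unipotent} if each of its eigenvalues $\mu$ in a
faithful algebraic representation is an algebraic number with $|\mu-1|_w<1$ at
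every place $w$ above $p$.
Such numbers $\mu$ form a group stable under all automorphisms of $\C$, and the
only roots of unity in it have $p$-power order.
So the condition does not depend on the representation.
It is preserved by $\mathrm{Aut}(\C/k)$.
It is also preserved by the automorphisms of $\Spin(n,1)$ that come from
isometries of $H^n$, since these are algebraic, up to complex conjugation when
$n=3$.

Suppose $g\in G(k)\subset GL_r(k)$ preserves a $\Z_p$-lattice $L$ in
$k^r\otimes\Q_p$.
Then $g$ is $p$-unipotent just when its action on $L/pL$ has $p$-power order.
So a subgroup of $G(k)$ with compact closure in $G_p$ consists of $p$-unipotent
elements just when that closure is pro-$p$.

\begin{lemma}\label{lem:lift}
Let $\Sigma$ be a finite set of primes, at least one of them odd.
Suppose that $\Lambda_U$ is torsion-free, and has pro-$p$ closure in $G_p$ for
each $p\in\Sigma$.
Then any closed hyperbolic manifold Laplace-isospectral to $M_U$ is isometric to
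$\pi(\Lambda')\backslash H^n$, where $\Lambda'\subset G(k)$ is commensurable
with $\Lambda_U$ and has pro-$p$ closure in $G_p$ for each $p\in\Sigma$.

If $n=3$, and all traces in $\Lambda_U$ are congruent to $2$ modulo a positive
integer $a$, then the same holds for $\Lambda'$.
\end{lemma}

{\bf Proof.}
By Lemma \ref{lem:comm} and Proposition \ref{prop:standard}(1), we may assume
that the group $\Gamma'$ of the manifold lies in $\Gad(k)$ and is commensurable
with $\pi(\Lambda_U)$.

Let $\gamma\in\Gamma'$ be generic.
By Lemma \ref{lem:indep}, some isometry of $H^n$ conjugates an element of
$\Lambda_U$ to a lift $g\in\Spin(n,1)$ of $\gamma$.
This $g$ is $p$-unipotent for all $p\in\Sigma$.
For $\sigma\in\mathrm{Aut}(\C/k)$ we have $\sigma(g)=zg$, with $z$ in the center
of $G$, which has order $2$ or $4$.
Both $g$ and $zg$ are $p$-unipotent for an odd $p$, so $z$ is too, and $z=1$.
Therefore $g\in G(k)$.

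Put $\Lambda=G(k)\cap\pi^{-1}(\Gamma')$.
It is commensurable with $\Lambda_U$, so for each $p\in\Sigma$ it preserves a
lattice $L_p\subset k^r\otimes\Q_p$.
Let $\Lambda'$ be the set of its elements that are $p$-unipotent for every
$p\in\Sigma$.
Membership depends only on the action on the finite groups $L_p/pL_p$.
So $\pi(\Lambda')$ is a union of cosets of a subgroup of finite index in
$\Gamma'$.
It contains every generic element, and hence by Lemma \ref{lem:sieve}(2) it is
all of $\Gamma'$.

Thus every element of $\Lambda$ is $\pm1$ times an element of $\Lambda'$.
The image of $\Lambda$ in $GL(L_p/pL_p)$ is therefore a central extension of a
$p$-group.
It is nilpotent, so its elements of $p$-power order form a subgroup.
It follows that $\Lambda'$ is a group.
It does not contain $-1$, so $\pi$ maps it isomorphically onto $\Gamma'$.

Finally, let $n=3$.
If $g\in\Lambda'$ has generic image, it is the lift found above, so its trace is
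a trace from $\Lambda_U$ or the complex conjugate of one.
Either way $(\tr g-2)/a$ is an algebraic integer.
Since the trace modulo $a$ factors through a finite quotient of $\Lambda'$,
Lemma \ref{lem:sieve}(2) extends this to all $g\in\Lambda'$.
\proofend

For part 2 of Theorem \ref{th:main} we need arbitrarily small local subgroups
that can be recognized by their traces.
Katz and McReynolds \cite[\S3]{km} recognize principal congruence subgroups of
$SL_2$ in this way, and show that this can fail at ramified primes above $2$.
The following variant works at every prime.

Let $B_v$ be a quaternion algebra over a $p$-adic field with integers $\OO$ and
maximal ideal $\mathfrak p$, let $\nu$ be its reduced norm, and let $B_v^0$ be
its trace-zero part.
An $\OO$-lattice $L$ in $B_v^0$ is \emph{$a$-maximal} if it is maximal subject
to $\nu(L)\subset a\OO$.
For such a lattice put
\[
J(L)=\{g\in B_v:\ \nu(g)=1,\ \ \tr g\in2+a\OO,\ \ g-\tfrac12\tr g\in L\}.
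\]

\begin{lemma}\label{lem:local}
Let $0\neq a\in4\mathfrak p$, and let $L$ be $a$-maximal.
A compact open subgroup of the norm-one group, all of whose traces lie in
$2+a\OO$, is contained in a $B_v^\times$-conjugate of $J(L)$.

If $L_1$ is $1$-maximal and $a=p^{2j}$, then for large $j$ the sets
$J(p^jL_1)$ are open pro-$p$ subgroups, and they shrink to the identity as
$j\to\infty$.
\end{lemma}

{\bf Proof.}
Write $g=s_g+x_g$, with $s_g=\frac12\tr g\in1+\frac a2\OO$ and $x_g\in B_v^0$.
For $g,h$ in the subgroup,
\[
\nu(x_g)=1-s_g^2\in a\OO,\qquad
\tr(x_gx_h)=\tr(gh)-2s_gs_h\in a\OO .
\]
On $B_v^0$ we have $\nu(x+y)=\nu(x)+\nu(y)-\tr(xy)$.
So $\nu$ takes values in $a\OO$ on the lattice spanned by the $x_g$, which
therefore lies in an $a$-maximal lattice $L'$.
The subgroup lies in $J(L')$.
Any two $a$-maximal lattices are isometric \cite[91:2]{omeara}, and every
isometry of $B_v^0$ is, up to sign, conjugation by an element of $B_v^\times$.
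This proves the first statement.

The set $J(p^jL_1)$ is compact, open in the norm-one group, and closed under
inversion.
The trace of $gh$ is $2s_gs_h+\tr(x_gx_h)$, and its trace-zero part is
$s_gx_h+s_hx_g+\frac12[x_g,x_h]$.
So the set is closed under multiplication once $p^j[L_1,L_1]\subset2L_1$.
These groups visibly shrink to the identity, and so are eventually pro-$p$.
\proofend

{\bf Completion of the proof of Theorem \ref{th:main}.}
First we construct the manifolds.
For part 1, let $R$ be the empty set.
For part 2, where $M_0$ is covered by $M_{U_0}$, choose a finite set of primes
$R$ containing the prime divisors of $D$, and a large $j$, so that
\[
\prod_{p\in R}J_p\times\prod_{p\notin R}G(\OO_p)\subset U_0 .
\]
Here $J_p$ is the product, over the places above $p$, of the groups
$J(p^jL_1)$ of Lemma \ref{lem:local}.

Choose a compact open subgroup $W=\prod W_p$ of $\Gad(\Af)$ such that $W_p$
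normalizes $J_p$ for $p\in R$, and $W_p=\Gad(\OO_p)$ for the other primes not
dividing $D$.
Let $S$ be a finite set of at least two primes, disjoint from $R$, such that
$R\cup S$ contains the prime divisors of $D$ and
\begin{equation}\label{eq:class}
\Gad(\Af)=\Gad(k)\cdot\prod_{p\in S}\Gad_p\cdot W .
\end{equation}
Such sets exist.
By Proposition \ref{prop:standard}(3) there are finitely many double cosets
$\Gad(k)bW$.
Each has a representative that is trivial at almost all primes, and also at the
primes in $R$ (by weak approximation in $B^\times$, if $R$ is non-empty).
It is enough for $S$ to contain the primes at which some representative is
non-trivial.

For each prime $p$ fix a maximal pro-$p$ subgroup $I_p$ of $G_p$, contained in
$G(\OO_p)$ if $p\nmid D$. Put
\[
U=\prod_pU_p=\prod_{p\in R}J_p\times\prod_{p\in S}I_p
\times\prod_{p\notin R\cup S}G(\OO_p).
\]
The order of a torsion element of $\Lambda_U$ is a power of two different
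primes, so $\Lambda_U$ is torsion-free and $M_U$ is a manifold.
Adding primes to $S$ one at a time gives an infinite tower of such manifolds,
and in part 2 they all cover $M_0$.
We show that $M_U$ is solitary.

Let $M'=\pi(\Lambda')\backslash H^n$ be Laplace-isospectral to $M_U$, with
$\Lambda'$ as in Lemma \ref{lem:lift} for $\Sigma=R\cup S$.
Choose groups $U'_p\subset G_p$ containing $\Lambda'$ as follows.
For $p\in R$, the traces in $\Lambda'$ are congruent to $2$ modulo $p^{2j}$, so
by Lemma \ref{lem:local} we can take a $\Gad_p$-conjugate of $J_p$.
For $p\in S$, take a maximal pro-$p$ subgroup.
For all other $p$, take the closure of $\Lambda'$.
The closure of $\Lambda'$ in $G(\Af)$ is compact and open, being commensurable
with $U$.
So $U'_p=U_p$ for almost all $p$, and $U'=\prod U'_p$ is compact and open.

By Proposition \ref{prop:standard}(4,5) we have $\vol(U'_p)\leq\vol(U_p)$ for
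every $p$.
Neither $\Lambda_U$ nor $\Lambda_{U'}$ contains $-1$, so
Proposition \ref{prop:standard}(2) gives
\[
1=\frac{\Vol(M')}{\Vol(M_U)}
=[\Lambda_{U'}:\Lambda']\prod_p\frac{\vol(U_p)}{\vol(U'_p)} .
\]
Every factor on the right is at least $1$, so every factor equals $1$.
Thus $M'=M_{U'}$, and $U'=bUb^{-1}$ for some $b\in\Gad(\Af)$.

Conjugating $U'$ by an element of $\Gad(k)$ changes $M_{U'}$ only by an
isometry.
For $p\notin S$ the group $W_p$ normalizes $U_p$, so by (\ref{eq:class}) we can
arrange that $U'_p=U_p$ for all such $p$.
For $p\in S$, both $U_p$ and $U'_p$ are maximal pro-$p$ subgroups, so they are
conjugate by an element of $G_p$ itself.
Now $U'=cUc^{-1}$ with $c\in G(\Af)$.
By Proposition \ref{prop:standard}(2) the open set $cU$ meets $G(k)$, so we may
take $c\in G(k)$.
Hence $M'$ is isometric to $M_U$.
\proofend

{\bf Note.}
For the even-dimensional example of section \ref{sec:ex} we have
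$\Gad=SO(q)$, $D=2$, $R=\emptyset$ and $S=\{2,3\}$.
To check (\ref{eq:class}), take $b\in\Gad(\Af)$.
Since $\Q(\sqrt2)$ has narrow class number one, the spinor norm of $b$ agrees
with a totally positive $t\in k$, up to local units and squares.
Being a sum of four squares, $t$ is the spinor norm of an element of $\Gad(k)$.
At odd primes every unit is the spinor norm of an element of $\Gad(\OO_p)$.
So we may assume that $b$ comes from $G(\Af)$, and then
Proposition \ref{prop:standard}(2) applies.

\section{Implications}\label{sec:imp}

So far the competing manifold has been hyperbolic.
The heat invariants allow us to widen the field.

\begin{prop}[Berger, Tanno; see \cite{tanno}]\label{prop:heat}
Let a closed Riemannian manifold be Laplace-isospectral to a closed hyperbolic
$n$-manifold, $n\geq3$.
If $n\leq5$, or if the manifold is Einstein, then it is hyperbolic.
\end{prop}

{\bf Proof.}
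The spectrum gives the dimension, the number of components, the volume, the
integral of the scalar curvature $\kappa$, and
\[
\int\Bigl(2|\mathrm{Weyl}|^2+\frac{2(6-n)}{n-2}|\mathrm{Ric}_0|^2
+c_n\kappa^2\Bigr),
\]
where $\mathrm{Ric}_0$ is the trace-free Ricci tensor and $c_n>0$.
By Cauchy--Schwarz, the last term alone contributes at least as much as the
whole integral for the hyperbolic manifold.
Under either hypothesis it follows that $\kappa$ is constant and both tensors
vanish.
\proofend

\begin{corollary}[Shape is determined]
In dimensions $3$, $4$ and $5$, the manifolds of Theorem \ref{th:main} are
determined by their Laplace spectra among all closed Riemannian manifolds.
In every dimension they are determined among closed Einstein manifolds.
\proofend
\end{corollary}

\begin{corollary}[Orientability is determined]
A closed Riemannian manifold Laplace-isospectral to a closed hyperbolic manifold
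$M$ of dimension $3$, $4$ or $5$ is orientable if and only if $M$ is.
\proofend
\end{corollary}

We can also remove the hypothesis on complex lengths from the theorem of Katz
and McReynolds, when the level is an odd integer.
Let $n=3$.
For a maximal order $\MM$ of $B$, let $X_\MM(m)$ be the quotient of $H^3$ by
the norm-one elements of $1+m\MM$.
It is a manifold when $m\geq3$.

\begin{corollary}[Principal congruence $3$-manifolds]\label{cor:principal}
Let $m>1$ be an odd integer, prime to the discriminant of $B$.
Every closed Riemannian manifold Laplace-isospectral to $X_\MM(m)$ is isometric
to $X_{\MM'}(m)$ for some maximal order $\MM'$ of $B$.
\end{corollary}

{\bf Proof.}
The manifold is hyperbolic by Proposition \ref{prop:heat}.
Apply Lemma \ref{lem:lift}, with $\Sigma$ the set of primes dividing $m$ and
$a=m^2$, to get $\Lambda'$.
At a place $v$ dividing $m$ the form $\nu$ is unimodular on
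$\MM_v\cap B_v^0$.
So $L=m(\MM_v\cap B_v^0)$ is $m^2$-maximal, and $J(L)\subset1+m\MM_v$.
By Lemma \ref{lem:local}, $\Lambda'\subset1+m\MM'_v$ for some maximal order
$\MM'_v$.
At any other place $\Lambda'$ is bounded, so it lies in a maximal order
$\MM'_v$, which we can take to be $\MM_v$ for almost all $v$.
These local orders are the completions of a maximal order $\MM'$, and our
manifold covers $X_{\MM'}(m)$.
Since $\MM$ and $\MM'$ are locally conjugate, $X_\MM(m)$ and $X_{\MM'}(m)$ have
the same volume. So the covering has degree one.
\proofend

The cubic field of section \ref{sec:ex} has narrow class number one, so all
maximal orders of the algebra there are conjugate \cite[\S6.7]{macreid}.
This accounts for the $3$-dimensional examples.

\section{Limitations}

For $n\geq6$ we have not excluded a competitor that is not Einstein.
That would follow if the spectrum detects constant negative curvature in those
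dimensions.

We have proved part 2 of Theorem \ref{th:main} only for $n=3$.
Lemma \ref{lem:local} works because every rotation of $B_v^0$ is a conjugation,
and this fails for larger Lie algebras.

The restriction for $n\equiv1\pmod4$ enters only through
Lemma \ref{lem:comm}.
In those dimensions Prasad and Rapinchuk \cite{pr} construct incommensurable
arithmetic manifolds whose lengths agree up to rational multiples.
For an arbitrary arithmetic class, our proof shows that $M_U$ is determined by
its spectrum among the manifolds commensurable with it.

\begin{thebibliography}{99}

\bibitem{bp}
A. Bartel and A. Page.
Vign\'eras orbifolds: isospectrality, regulators, and torsion homology.
Preprint, 2024.

\bibitem{borel}
A. Borel.
Density and maximality of arithmetic subgroups.
\emph{J. Reine Angew. Math.} 224 (1966).

\bibitem{chlr}
T. Chinburg, E. Hamilton, D. D. Long and A. W. Reid.
Geodesics and commensurability classes of arithmetic hyperbolic 3-manifolds.
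\emph{Duke Math. J.} 145 (2008).

\bibitem{dr:verso}
P. G. Doyle and J. P. Rossetti.
Isospectral hyperbolic surfaces have matching geodesics.
\emph{New York J. Math.} 14 (2008).

\bibitem{dr:orb}
P. G. Doyle and J. P. Rossetti.
Laplace-isospectral hyperbolic 2-orbifolds are representation-equivalent.
arXiv:1103.4372.

\bibitem{garibaldi}
S. Garibaldi.
Outer automorphisms of algebraic groups and determining groups by their
maximal tori.
\emph{Michigan Math. J.} 61 (2012).

\bibitem{hm}
C. Hodgson and H. Masai.
On the number of hyperbolic 3-manifolds of a given volume.
\emph{Contemp. Math.} 597 (2013).

\bibitem{jkz}
F. Jouve, E. Kowalski and D. Zywina.
Splitting fields of characteristic polynomials of random elements in
arithmetic groups.
\emph{Israel J. Math.} 193 (2013).

\bibitem{km}
J. Katz and D. B. McReynolds.
Isospectral congruence manifolds, spectral rigidity, and a converse to
Vign\'eras.
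arXiv:2610.39874.

\bibitem{lr}
A. Lubotzky and L. Rosenzweig.
The Galois group of random elements of linear groups.
\emph{Amer. J. Math.} 136 (2014).

\bibitem{macreid}
C. Maclachlan and A. W. Reid.
\emph{The Arithmetic of Hyperbolic 3-Manifolds}.
Springer, 2003.

\bibitem{mcreynolds}
D. B. McReynolds.
Isospectral locally symmetric manifolds.
\emph{Indiana Univ. Math. J.} 63 (2014).

\bibitem{nori}
M. V. Nori.
On subgroups of $GL_n(\F_p)$.
\emph{Invent. Math.} 88 (1987).

\bibitem{omeara}
O. T. O'Meara.
\emph{Introduction to Quadratic Forms}.
Springer, 1963.

\bibitem{pp}
W. Parry and M. Pollicott.
The Chebotarov theorem for Galois coverings of Axiom A flows.
\emph{Ergodic Theory Dynam. Systems} 6 (1986).

\bibitem{platrap}
V. Platonov and A. Rapinchuk.
\emph{Algebraic Groups and Number Theory}.
Academic Press, 1994.

\bibitem{pr}
G. Prasad and A. S. Rapinchuk.
Weakly commensurable arithmetic groups and isospectral locally symmetric
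spaces.
\emph{Publ. Math. IH\'ES} 109 (2009).
We use Theorems B, C, E, F and \S8 of the version arXiv:0705.2891.

\bibitem{rag}
M. S. Raghunathan.
\emph{Discrete Subgroups of Lie Groups}.
Springer, 1972.

\bibitem{reid}
A. W. Reid.
Traces, lengths, axes and commensurability.
\emph{Ann. Fac. Sci. Toulouse Math.} 23 (2014).

\bibitem{selberg}
A. Selberg.
Harmonic analysis and discontinuous groups in weakly symmetric Riemannian
spaces with applications to Dirichlet series.
\emph{J. Indian Math. Soc.} 20 (1956).

\bibitem{sunada}
T. Sunada.
Riemannian coverings and isospectral manifolds.
\emph{Ann. of Math.} 121 (1985).

\bibitem{tanno}
S. Tanno.
Eigenvalues of the Laplacian of Riemannian manifolds.
\emph{T\^ohoku Math. J.} 25 (1973).

\bibitem{tits:class}
J. Tits.
Classification of algebraic semisimple groups.
\emph{Proc. Sympos. Pure Math.} 9 (1966).

\bibitem{tits:local}
J. Tits.
Reductive groups over local fields.
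\emph{Proc. Sympos. Pure Math.} 33, part 1 (1979).

\bibitem{vigneras}
M.-F. Vign\'eras.
Vari\'et\'es riemanniennes isospectrales et non isom\'etriques.
\emph{Ann. of Math.} 112 (1980).

\bibitem{weisfeiler}
B. Weisfeiler.
Strong approximation for Zariski-dense subgroups of semisimple algebraic
groups.
\emph{Ann. of Math.} 120 (1984).

\bibitem{wolpert}
S. Wolpert.
The length spectra as moduli for compact Riemann surfaces.
\emph{Ann. of Math.} 109 (1979).

\end{thebibliography}
\end{document}
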